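\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\RHom}{\mathrm{\mathbb{R}Hom}}
\newcommand{\cHom}{\mathcal{H}om}

\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}

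\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ra}{\rightarrow}
\newcommand{\red}{\rightsquigarrow}

\numberwithin{equation}{section}

\begin{document}
\title{Doubled glueings and cancellation of semiorthogonal components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glueing two triangulated categories along a bimodule can create admissible subcategories which occur in neither of them. We show that, for smooth and proper categories and a bimodule of the form $M\oplus M$, no connected subcategory without non-trivial gradings is created in this way. In particular, such a glueing has a full exceptional collection only if both pieces do. The same method gives a cancellation theorem for smooth projective varieties: if $Y$ is not uniruled and $\Dcal^b(Y)$ embeds in $\Dcal^b(X\times\Pbb^1)$, then it embeds in $\Dcal^b(X)$. It also shows that $\Pbb^3$, $\Pbb^4$ and $\Pbb^5$ carry no phantom with vanishing first Hochschild cohomology.
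\end{abstract}
\maketitle

\section{Introduction}

A semiorthogonal decomposition presents a triangulated category as a glueing of smaller ones, and one would like to treat the pieces as invariants of the whole. This hope lies behind stratifications of derived module categories and behind the categorical approach to rationality problems (see \cite{Kuznetsov16}). It is justified for piecewise hereditary algebras, by the Jordan--H\"older theorem of Angeleri H\"ugel, Koenig and Liu \cite{AKL12}. In general it fails: counterexamples were given by B\"ohning, Graf von Bothmer and Sosna in \cite{BBS14}, by Kuznetsov, using a quiver of Bondal, in \cite{Kuznetsov13}, and by Kalck in \cite{Kalck16}. Orlov showed in \cite{Orlov16b} how to produce new components by glueing, Krah found in \cite{Krah24} a phantom on a rational surface (see \cite{MXY26} for further ones), and Efimov embedded phantoms into categories with full exceptional collections in \cite{Efimov23}.

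These examples leave open the problem of deciding which glueings create new components. The first case to consider is a product $X\times\Pbb^1$, whose derived category is glued from two copies of $\Dcal^b(X)$ along two copies of the diagonal bimodule. If $\Dcal^b(Y)$ embeds in $\Dcal^b(X\times\Pbb^1)$, does it embed in $\Dcal^b(X)$? Some condition on $Y$ is needed to exclude $Y=X\times\Pbb^1$. The closest results known to us are due to Pirozhkov, who classified the admissible subcategories of $\Pbb^2$ in \cite{Pirozhkov23a}, and described those of products $X\times Z$ in \cite{Pirozhkov23b} when $X$ has a finite Albanese morphism. These results depend on the geometry of the ambient variety. We put no condition on the categories being glued, and restrict the component instead.

We work over an algebraically closed field of characteristic zero, with saturated categories, i.e., perfect derived categories of smooth and proper dg categories. We call such a category \emph{inert} if, roughly speaking, every grading on it is trivial (definition \ref{def inert}). Categories with $\HH^1=0$ are inert, and so is $\Dcal^b(Y)$ for every smooth projective variety $Y$ without a non-trivial $\Gm$-action. We write $\rho$ for the rank of the numerical Grothendieck group. Our main theorem reads as follows.
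\\

\noindent\textbf{Theorem} (Theorem \ref{main})
\textit{Let $\Dcal$ be the glueing of saturated categories $\Acal$ and $\Bcal$ along a bimodule $M\oplus M$ with finite dimensional cohomology. For every semiorthogonal decomposition $\Dcal=\langle\Dcal_1,\dots,\Dcal_n\rangle$ there are semiorthogonal decompositions $\Acal=\langle\Acal_1,\dots,\Acal_n\rangle$ and $\Bcal=\langle\Bcal_1,\dots,\Bcal_n\rangle$ such that, for each $i$,
\begin{enumerate}
\item[(a)] $\rho(\Dcal_i)=\rho(\Acal_i)+\rho(\Bcal_i)$;
\item[(b)] if $\Dcal_i$ is inert, then $\Dcal_i\simeq\Acal_i\oplus\Bcal_i$.\\
\end{enumerate}}

Hence $\Dcal$ has a full exceptional collection if and only if both $\Acal$ and $\Bcal$ have one. This is false for a single copy of $M$, and additive invariants cannot detect the difference (example \ref{ex krah}). For varieties we obtain the following answer to the question above.
\\

\noindent\textbf{Theorem} (Theorem \ref{cancellation})
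\textit{Let $X$ and $Y$ be connected smooth projective varieties, and let $P$ be a product of projective spaces with dimensions of the form $2^r-1$. Suppose that $Y$ has no non-trivial $\Gm$-action, for instance that $Y$ is not uniruled. Then $\Dcal^b(Y)$ embeds fully faithfully in $\Dcal^b(X\times P)$ if and only if it embeds fully faithfully in $\Dcal^b(X)$.}
\\

We also prove that every inert admissible subcategory of $\Dcal^b(\Pbb^n)$ is generated by an exceptional collection when $n+1$ is a sum of two powers of $2$ (corollary \ref{phantoms}). We do not settle the cancellation question for projective spaces of the remaining dimensions, nor do we exclude phantoms which are not inert.

The proofs rest on one construction. Give one of the two copies of $M$ weight one, and convert this weight into cohomological degree. The bimodule becomes $M\oplus M[1]$, which deforms to the cone of the identity of $M$, so that the glueing falls apart. Semiorthogonal decompositions survive both steps, and inert components are not changed by them. The separate steps have precedents. The invariance of decompositions under connected groups is due to Kawatani and Okawa \cite{KawataniOkawa15}, their descent to equivariant categories to Elagin \cite{Elagin12}, and their deformation theory to Hu \cite{Hu18} and to Belmans, Okawa and Ricolfi \cite{BOR20}. Deformations of graded gentle algebras, among which is the graded Kronecker algebra, were studied by Barmeier, Schroll and Wang \cite{BSW}. We prove the versions that we need directly.

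The plan of the paper is the following. Section 2 collects what we use about saturated categories, glueing and gradings, and section 3 introduces inert categories. In section 4 we follow a semiorthogonal decomposition through a regrading and a deformation. This is applied to doubled glueings in section 5 and to products with projective spaces in section 6.

\section{Preliminaries}

We fix an algebraically closed field $\K$ of characteristic zero. All dg categories are small and $\K$-linear, and modules are right dg modules. For a dg category $\Lambda$ we write $\Dcal(\Lambda)$ for its derived category, $\per\Lambda$ for the subcategory of compact objects, and $h_x=\Lambda(-,x)$ for a representable module. Complexes of morphisms between modules are denoted by $\cHom$.

\subsection{Saturated categories}\label{saturated}
A \textbf{semiorthogonal decomposition} $\Dcal=\langle\Dcal_1,\dots,\Dcal_n\rangle$ is a sequence of thick subcategories, possibly zero, such that $\Hom(\Dcal_j,\Dcal_i)=0$ for $j>i$ and every object is an iterated extension of objects of the $\Dcal_i$. These objects, one for each $i$, are its \textbf{components}. We will use the following standard fact several times.

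\begin{lemma}\label{summands}
Let $\Pcal$ and $\Qcal$ be thick subcategories of a triangulated category with split idempotents, such that $\Hom(\Qcal,\Pcal)=0$. The objects $X$ which fit into a triangle $Q\ra X\ra P\ra Q[1]$ with $Q\in\Qcal$ and $P\in\Pcal$ form a thick subcategory.
\end{lemma}
\begin{proof}
They form a triangulated subcategory by the octahedral axiom. An idempotent of $X$ extends uniquely to an endomorphism of the triangle, which is therefore idempotent. Its image is again a triangle by \cite[proposition 1.2.3]{Neeman01}.
\end{proof}

A \textbf{saturated category} is a category $\per\Lambda$, together with its enhancement, where $\Lambda$ is smooth and proper. The symbol $\simeq$ between saturated categories denotes a Morita equivalence. Examples are $\Dcal^b(X)$ for a smooth projective variety $X$ and $\Dcal^b(R)$ for a finite dimensional algebra $R$ of finite global dimension. A saturated category is the thick closure of one object, and every module over it whose values have finite dimensional cohomology is perfect. The terms of its semiorthogonal decompositions are admissible and again saturated (see \cite{BondalKapranov89}, \cite{LuntsSchnuerer14} and \cite{Orlov16a}). We call it \textbf{connected} if it is non-zero and not a direct sum of two non-zero categories.

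Let $N(\Dcal)$ be the quotient of $K_0(\Dcal)\otimes\Q$ by the kernel of the Euler form; the left and right kernels agree by Serre duality. Its dimension $\rho(\Dcal)$ is finite by the Riemann--Roch theorem of \cite{Shklyarov13}. A semiorthogonal decomposition gives $N(\Dcal)=\bigoplus_iN(\Dcal_i)$.

\subsection{Glueing}
We say that a dg category $\Lambda$ is \textbf{triangular} if it is proper and its objects are partitioned into full subcategories $\Lambda_1,\dots,\Lambda_m$ such that
\begin{enumerate}
\item $\Lambda(x,y)=0$ whenever $x\in\Lambda_j$, $y\in\Lambda_i$ and $j>i$;
\item each $\Lambda_j$ is smooth, and $H^0(\Lambda_j)\ra\per\Lambda_j$ is an equivalence.
\end{enumerate}
Then $\per\Lambda=\langle\per\Lambda_1,\dots,\per\Lambda_m\rangle$, and this category is saturated (\cite[theorem 3.24]{LuntsSchnuerer14}).

Every saturated category has a model as in (2). Choose such models $\Lambda_1$ and $\Lambda_2$ for $\Acal$ and $\Bcal$, and let $M$ be a dg bimodule over them whose values have finite dimensional cohomology. Setting $\Lambda(x,y)=M(x,y)$ for $x\in\Lambda_1$ and $y\in\Lambda_2$ defines a triangular dg category. We call $\per\Lambda$ the \textbf{glueing} of $\Acal$ and $\Bcal$ along $M$. Every saturated category with a decomposition $\langle\Acal,\Bcal\rangle$ is of this form \cite[section 3]{Orlov16a}.

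\subsection{Weights}
A dg category is \textbf{graded} if each morphism complex is a direct sum of subcomplexes $\Lambda(x,y)_w$, $w\in\Z$, compatibly with composition. We call $w$ the \textbf{weight}, and write $\wt f$ and $|f|$ for the weight and the cohomological degree of a homogeneous element. A \textbf{graded triangular} dg category is a triangular dg category with a grading whose weights lie in a finite interval $[0,W]$, and for which every $\Lambda_j$ has weight zero.

Let $\Lambda$ be graded triangular and let $\Dcal^{\gr}(\Lambda)$ be the derived category of graded modules, with morphisms of weight zero. The twist $\langle k\rangle$ raises weights by $k$, and $U:\Dcal^{\gr}(\Lambda)\ra\Dcal(\Lambda)$ forgets them. The functor $U$ has a right adjoint $R$, given by
\[
RN=\bigoplus_{w\in\Z}Nz^w,\qquad (nz^w)f=(nf)z^{w+\wt f}.
\]
The unit $X\ra RUX$, $x\mapsto xz^{\wt x}$, has a natural retraction, which sends $xz^w$ to the part of $x$ of weight $w$. In particular $\Hom(X,-)$ is a direct summand of $\Hom(UX,U-)$.

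A \textbf{cell module} is a graded module with a finite filtration whose subquotients, its \textbf{cells}, have the form $h_x[n]\langle k\rangle$. For cell modules $C$ and $C'$, the complex $\cHom(UC,UC')$ is graded, with finitely many weights. We denote it by $\cHom(C,C')$ and its cohomology by $\Hom^*(C,C')=\bigoplus_w\Hom^*(C,C')_w$. By a \textbf{graded object} we mean an object $X$ of $\Dcal^{\gr}(\Lambda)$ with $UX\in\per\Lambda$.

\begin{lemma}\label{cells}
Every graded object is isomorphic in $\Dcal^{\gr}(\Lambda)$ to a cell module.
\end{lemma}
\begin{proof}
If $UX$ is compact, then $\Hom(UX,U-)$ commutes with coproducts, and so does its summand $\Hom(X,-)$. Hence $X$ lies in the thick closure of the $h_x\langle k\rangle$. For fixed $j$, the finite sums of objects $h_x\langle k\rangle$ with $x\in\Lambda_j$ form a thick subcategory, equivalent to a direct sum of copies of $\per\Lambda_j$ indexed by $k$. These subcategories are semiorthogonal, so lemma \ref{summands} shows that $X$ is an iterated extension of their objects.
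\end{proof}

\subsection{Regrading}\label{regrading}
For $s\in\Z$, let $\Lambda^{(s)}$ have the same objects, morphisms, weights and differential as $\Lambda$, but give $f$ the degree $|f|-s\wt f$ and compose by
\begin{equation}\label{sign}
g*f=(-1)^{s(\wt g)|f|}gf.
\end{equation}
Here $|f|$ is the old degree. This product is associative, and
\[
d(g*f)=dg*f+(-1)^{|g|-s\wt g}\,g*df.
\]
So $\Lambda^{(s)}$ is again a graded triangular dg category.

The same formulas, with $g$ an element of a graded module $X$, define a graded $\Lambda^{(s)}$-module $X^{(s)}$. A homogeneous map $X\ra Y$ of weight zero is $\Lambda$-linear if and only if it is $\Lambda^{(s)}$-linear, and its degree and its differential do not change. We obtain a triangle equivalence $\Dcal^{\gr}(\Lambda)\ra\Dcal^{\gr}(\Lambda^{(s)})$ which fixes each $h_x$. The map $x\mapsto(-1)^{sk|x|}x$ is an isomorphism
\begin{equation}\label{twist}
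(X\langle k\rangle)^{(s)}\cong X^{(s)}\langle k\rangle[sk].
\end{equation}
Thus regrading preserves cell modules. It leaves the dg algebra $\cHom(C,C)_0$ unchanged, and it changes $\Hom^*(C,C')_w$ only by a shift of degree.

\section{Inert categories}

The \textbf{Euler derivation} of a graded dg algebra, or of its cohomology, multiplies each homogeneous element by its weight.

\begin{definition}\label{def inert}
A saturated category $\Pcal$ is \textbf{inert} if, for every graded dg algebra $E$ with $\per E\simeq\Pcal$, the Euler derivation of $H^*(E)$ has the form $[h,-]$ for some $h\in H^0(E)$.
\end{definition}

Such a grading arises merely by assigning weights to direct summands, as the next lemma shows.

\begin{lemma}\label{inner}
Let $E$ be a proper graded dg algebra such that the Euler derivation of $H=H^*(E)$ is $[h,-]$, with $h\in H^0(E)$. Then $1$ is a finite sum of orthogonal idempotents $e_k\in H^0(E)_0$, $k\in\Z$, such that $e_lHe_k$ is concentrated in weight $l-k$.
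\end{lemma}
\begin{proof}
The Euler derivation preserves weights, so we may replace $h$ by its part of weight zero. Write $1=\sum_{\mu\in\K}p_\mu$, where the $p_\mu$ are orthogonal idempotents of $\K[h]$ and $(h-\mu)p_\mu$ is nilpotent. The only eigenvalue of $[h,-]$ on $p_\nu Hp_\mu$ is $\nu-\mu$. So this space is zero unless $\nu-\mu$ is an integer, and then it has weight $\nu-\mu$. Choose a function $\kappa:\K\ra\Z$ with $\kappa(\mu+1)=\kappa(\mu)+1$ and put $e_k=\sum_{\kappa(\mu)=k}p_\mu$.
\end{proof}

Part (2) of the following proposition is an instance of Rouquier's description of the connected group of autoequivalences of a variety \cite{Rouquier11}.

\begin{proposition}\label{criteria}
The following saturated categories are inert.
\begin{enumerate}
\item Any $\Pcal$ with $\HH^1(\Pcal)=0$, for example $\per\K$.
\item $\Dcal^b(Y)$, where $Y$ is a smooth projective variety with no non-trivial action of $\Gm$.
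\end{enumerate}
\end{proposition}
\begin{proof}
Let $E$ be a graded dg algebra such that $\per E$ is equivalent to the given category.

(1): The Euler derivation of $E$ is a Hochschild cocycle of degree one, so it is the coboundary of a cochain $(h,\varphi_1,\varphi_2,\dots)$ of degree zero. In arity zero this says that $h$ is a cycle. In arity one it says that the Euler derivation is homotopic to $\pm[h,-]$.

(2): For $c\in\K^\times$ let $\sigma_c$ be the automorphism $f\mapsto c^{\wt f}f$ of $E$, and let $E_c$ be the bimodule $E$ with right action twisted by $\sigma_c$. The $E_c$ are the fibres of the bimodule $E\otimes\K[z^{\pm1}]$ with right action twisted by $f\mapsto fz^{\wt f}$. This bimodule is perfect over $\K[z^{\pm1}]$. Since $E$ is smooth, it is perfect over $E^{op}\otimes E\otimes\K[z^{\pm1}]$. By \cite{Toen07} it corresponds to an object $\Kcal$ of $\Dcal^b(Y\times Y\times\Gm)$. The fibres $\Kcal_c$ are kernels of autoequivalences $\Phi_c$, with $\Kcal_1\cong\Ocal_\Delta$ and $\Phi_c\Phi_{c'}\cong\Phi_{cc'}$.

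Let $S$ be the set of those $c$ for which $\Phi_c$ sends skyscraper sheaves of closed points to such sheaves. For $c\in S$, Nakayama's lemma and the local criterion for flatness show that, near $Y\times Y\times\{c\}$, the object $\Kcal$ is a sheaf which is flat over $Y\times\Gm$ (compare \cite[lemma 4.3]{Bridgeland99}). As $Y$ is proper, $S$ is open. It also contains $1$ and is closed under products, so $S=\K^\times$. Hence $\Kcal$ is a line bundle on the graph of a morphism $Y\times\Gm\ra Y$. This morphism is an action, and is therefore trivial. Every line bundle on $Y\times\Gm$ is pulled back from $Y$, so $\Kcal_c\cong\Kcal_1$ for all $c$.

It follows that $H^*(E_c)\cong H^*(E)$ as bimodules, so $\sigma_c$ acts on $H^*(E)$ as conjugation by a unit of $H^0(E)$. The one-parameter group $\sigma$ thus lies in the image of the algebraic group $H^0(E)^\times$ in $\mathrm{Aut}(H^*(E))$. In characteristic zero the Lie algebra of this image consists of the derivations $[h,-]$, and it contains the derivative of $\sigma$, which is the Euler derivation.
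\end{proof}

If $\Gm$ acts non-trivially on a connected variety $Y$, then the closures of its orbits cover $Y$ by rational curves. So (2) applies whenever $Y$ is not uniruled.

\section{Regrading and deforming decompositions}

It is convenient to have a name for the conclusion we are aiming at.

\begin{definition}
Let $\Dcal$ and $\Dcal'$ be saturated categories. We say that $\Dcal$ \textbf{reduces to} $\Dcal'$, and write $\Dcal\red\Dcal'$, if for every semiorthogonal decomposition $\Dcal=\langle\Dcal_1,\dots,\Dcal_n\rangle$ there is a semiorthogonal decomposition $\Dcal'=\langle\Dcal'_1,\dots,\Dcal'_n\rangle$ such that $\rho(\Dcal'_i)=\rho(\Dcal_i)$ for all $i$, and $\Dcal_i'\simeq\Dcal_i$ whenever $\Dcal_i$ is inert.
\end{definition}

This relation is transitive. For the rest of the section we fix the following data.
\begin{itemize}
\item $\Lambda$ is a graded triangular dg category and $s$ is an integer;
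\item $\delta$ is a derivation of $\Lambda^{(s)}$ of degree $1$ and weight $-1$, such that $(d+\delta)^2=0$;
\item $\Gamma$ is the (ungraded) dg category obtained from $\Lambda^{(s)}$ by replacing $d$ with $d+\delta$.
\end{itemize}
The morphism complexes of $\Gamma$ have a finite filtration by weight, so $\Gamma$ is proper. Since $\delta$ vanishes in weight zero, $\Gamma$ is triangular with the same subcategories $\Lambda_j$.

\begin{theorem}\label{reduction}
In this situation, $\per\Lambda\red\per\Gamma$.
\end{theorem}

The proof needs three lemmas. The first says that an arbitrary decomposition of $\per\Lambda$ is compatible with the grading.

\begin{lemma}\label{equivariance}
Let $\per\Lambda=\langle\Pcal,\Qcal\rangle$ and let $X$ be a graded object. Then there is a triangle of graded objects $Q\ra X\ra P\ra Q[1]$ with $UQ\in\Qcal$ and $UP\in\Pcal$.
\end{lemma}
\begin{proof}
For a module $N$ and $c\in\K^\times$, let $N^c$ be $N$ with the action of $f$ multiplied by $c^{\wt f}$. This is an action of $\K^\times$ on $\per\Lambda$, and $N^c$ is the cone of $z-c$ on $URN$. Choose generators $P_0$ of $\Pcal$ and $Q_0$ of $\Qcal$, and consider the complex of $\K[z^{\pm1}]$-modules
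\[
T=\RHom_\Lambda(Q_0,URP_0).
\]
Its total cohomology is finitely generated. Indeed, $Q_0$ is perfect, and with $h_x$ in place of $Q_0$ we would get $P_0(x)\otimes\K[z^{\pm1}]$. The derived fibre of $T$ at $c$ is $\RHom_\Lambda(Q_0,P_0^c)$, which vanishes if and only if $\Pcal^c\subseteq\Pcal$. It vanishes at $c=1$, so the cohomology of $T$ is torsion and all but finitely many fibres vanish. The set of $c$ with $\Pcal^c\subseteq\Pcal$ is thus cofinite and closed under products, so it is all of $\K^\times$. Hence $T$ is acyclic.

Write $\Loc$ for the localising subcategory generated by a class of objects. We have $\Dcal(\Lambda)=\langle\Loc\Pcal,\Loc\Qcal\rangle$, so the vanishing of $T$ gives $UR(\Pcal)\subseteq\Loc\Pcal$. Since $\Qcal$ is admissible, the same argument applies to $\langle\Qcal,{}^\perp\Qcal\rangle$ and gives $UR(\Qcal)\subseteq\Loc\Qcal$.

Let $\Pcal^{\gr}$ and $\Qcal^{\gr}$ be the preimages of $\Loc\Pcal$ and $\Loc\Qcal$ under $U$. They are thick, and $\Hom(\Qcal^{\gr},\Pcal^{\gr})=0$ because $U$ is faithful. Applying $R$ to the decomposition triangle of $UX$ exhibits $RUX$ as an extension of an object of $\Pcal^{\gr}$ by an object of $\Qcal^{\gr}$. As $X$ is a summand of $RUX$, lemma \ref{summands} gives a triangle $Q\ra X\ra P\ra Q[1]$ with $Q\in\Qcal^{\gr}$ and $P\in\Pcal^{\gr}$. By uniqueness of components, $UQ$ and $UP$ are the components of $UX$, so they lie in $\Qcal$ and $\Pcal$.
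\end{proof}

\begin{definition}
A \textbf{lift} of a cell module $C$ over $\Lambda$ is a $\Gamma$-module $\widetilde C$ obtained from $C^{(s)}$ by adding terms of negative weight to the differential. A lift of a graded object is a lift of any cell module isomorphic to it in $\Dcal^{\gr}(\Lambda)$.
\end{definition}

Lifts need not exist, and they need not be unique. The representable $\Gamma$-module at $x$ is a lift of $h_x$. By (\ref{twist}), if $\widetilde C$ is a lift of $C$, then $\widetilde C[sk]$ is isomorphic to a lift of $C\langle k\rangle$.

\begin{lemma}\label{lifts}
Let $\widetilde C$ and $\widetilde C'$ be lifts of cell modules $C$ and $C'$.
\begin{enumerate}
\item $\widetilde C$ has a finite filtration with one subquotient $h_x[n+sk]$ for each cell $h_x[n]\langle k\rangle$ of $C$. In particular it is perfect.
\item If $\Hom^*(C,C')=0$, then $\RHom_\Gamma(\widetilde C,\widetilde C')=0$.
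\item If $\Hom^*(C,C)$ is concentrated in weight zero, then the dg algebras $\cHom(\widetilde C,\widetilde C)$ and $\cHom(C,C)$ are quasi-isomorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Without its differential, $C^{(s)}$ is free, with one homogeneous generator for each cell. Order the generators by weight, and those of equal weight by the filtration of $C$. Let $g$ be a generator of weight $k$. Since $\Lambda$ has no negative weights, $dg$ involves only generators of weight at most $k$ which precede $g$ in the filtration of $C$. The added terms involve only generators of weight less than $k$. So the new differential of $g$ involves only earlier generators.

(2) and (3): By (1), the complex $\cHom(\widetilde C,\widetilde C')$ computes $\RHom_\Gamma(\widetilde C,\widetilde C')$. Let $F_w$ be the span of its elements of weight at most $w$. The $F_w$ form a finite filtration by subcomplexes, with
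\[
F_w/F_{w-1}=\cHom(C^{(s)},C'^{(s)})_w.
\]
By subsection \ref{regrading}, the cohomology of this quotient is a shift of $\Hom^*(C,C')_w$. This proves (2). In (3) the quotients with $w\neq0$ are acyclic, so we have quasi-isomorphisms of dg algebras
\[
\cHom(\widetilde C,\widetilde C)\longleftarrow F_0\longrightarrow F_0/F_{-1}=\cHom(C,C)_0\longrightarrow\cHom(C,C).\qedhere
\]
\end{proof}

\begin{lemma}\label{lifting triangles}
Let $Q\ra X\ra P\ra Q[1]$ be a triangle of graded objects such that $\Hom^*(Q,P)_w=0$ for all $w<0$. For every lift $\widetilde X$ of $X$ there is a triangle
\[
\widetilde Q\longrightarrow\widetilde X\longrightarrow\widetilde P\longrightarrow\widetilde Q[1]
\]
in $\per\Gamma$, in which $\widetilde Q$ and $\widetilde P$ are lifts of $Q$ and $P$.
\end{lemma}
\begin{proof}
The hypothesis is preserved by regrading, so we work over $\Lambda^{(s)}$ and drop the superscript. We may assume that $X$ is the cell module underlying $\widetilde X$, that $Q$ is a cell module, and that $P$ is the cone of a closed morphism $Q\ra X$. Thus $X$ is a submodule of $P$ with quotient $Q[1]$. Let $d$ be the differential of $P$.

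Consider operators $D$ of degree one on $P$ with the following properties:
\begin{enumerate}
\item[(i)] $D$ satisfies the Leibniz rule with respect to the differential $d+\delta$ of $\Gamma$;
\item[(ii)] $D-d$ is a sum of terms of negative weight;
\item[(iii)] $D$ restricts on $X$ to the differential of $\widetilde X$.
\end{enumerate}
One such operator is obtained by setting $D=d$ on the free generators coming from $Q[1]$. For any such $D$, the square $D^2$ is linear over $\Lambda^{(s)}$ by (i), has only terms of negative weight by (ii), and vanishes on $X$ by (iii). We regard it as an element of $\cHom(Q[1],P)$.

Suppose that $D^2\neq0$, and let $c$ be its term of highest weight $w<0$. Since $D$ commutes with $D^2$, the differential $d$ commutes with $c$. By hypothesis, $c=d\gamma+\gamma d$ for some $\gamma\in\cHom(Q[1],P)_w$ of degree one. Then $D-\gamma$ again satisfies (i)--(iii), and all terms of $(D-\gamma)^2$ have weight less than $w$. The complex $\cHom(Q[1],P)$ has finitely many weights, so after finitely many steps we reach $D^2=0$.

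Now $\widetilde P=(P,D)$ is a lift of $P$. It contains $\widetilde X$, and $\widetilde P/\widetilde X$ is a lift of $Q[1]$. This short exact sequence gives the required triangle.
\end{proof}

\begin{proof}[Proof of theorem \ref{reduction}]
Let $\per\Lambda=\langle\Dcal_1,\dots,\Dcal_n\rangle$. Define $\Dcal'_i$ to be the thick subcategory of $\per\Gamma$ generated by all lifts of graded objects $C$ with $UC\in\Dcal_i$.

\emph{Step 1: the decomposition.} The $\Dcal_i'$ are semiorthogonal by lemma \ref{lifts}(2). Let $X$ be a graded object with a lift $\widetilde X$. We apply lemmas \ref{equivariance} and \ref{lifting triangles} to split off first the component in $\Dcal_1$, then the component in $\Dcal_2$, and so on. This gives the following statement.
\begin{itemize}
\item[($*$)] There are graded objects $X_1,\dots,X_n$ such that the $UX_i$ are the components of $UX$, and $\widetilde X$ is an iterated extension of lifts $\widetilde X_i\in\Dcal_i'$ of the $X_i$, in the same order.
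\end{itemize}
Taking $X=h_x$ and using lemma \ref{summands}, we get $\per\Gamma=\langle\Dcal'_1,\dots,\Dcal'_n\rangle$. The $\widetilde X_i$ in ($*$) are then the components of $\widetilde X$.

\emph{Step 2: inert terms.} Choose $x_j\in\Lambda_j$ generating $\per\Lambda_j$, and apply ($*$) to $X=\bigoplus_jh_{x_j}$ with its representable lift. Both $UX$ and $\widetilde X$ are generators. Put $G=X_i$ and $\widetilde G=\widetilde X_i$. Then $UG$ generates $\Dcal_i$ and $\widetilde G$ generates $\Dcal_i'$. Taking for $G$ a cell module, we get a graded dg algebra $E=\cHom(G,G)$ with $\per E\simeq\Dcal_i$.

Suppose that $\Dcal_i$ is inert. The idempotents of lemma \ref{inner} lie in $H^0(E)_0$, which is the endomorphism ring of $G$ in $\Dcal^{\gr}(\Lambda)$. They give a finite decomposition $G\cong\bigoplus_kG_k$ into graded objects, such that $\Hom^*(G_k,G_l)$ has weight $l-k$. If $k$ is the least index which occurs, then the split triangle
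\[
G_k\longrightarrow G\longrightarrow\bigoplus_{l>k}G_l\longrightarrow G_k[1]
\]
satisfies the hypothesis of lemma \ref{lifting triangles}. By induction, $\widetilde G$ is an iterated extension of lifts $\widetilde G_k$ of the $G_k$. These lie in $\Dcal_i'$ by definition, so they generate it. Put
\[
C=\bigoplus_kG_k\langle-k\rangle,\qquad\widetilde C=\bigoplus_k\widetilde G_k[-sk].
\]
Then $\widetilde C$ is a lift of $C$ and $\Hom^*(C,C)$ has weight zero. Moreover, $UC$ generates $\Dcal_i$ and $\widetilde C$ generates $\Dcal'_i$. Lemma \ref{lifts}(3) now gives $\Dcal'_i\simeq\Dcal_i$.

\emph{Step 3: ranks.} Both $N(\per\Lambda)$ and $N(\per\Gamma)$ are identified with $N=\bigoplus_jN(\per\Lambda_j)$, by sending the class of $h_x$ to $[x]$. To a cell module $C$ we attach the element
\[
[C]_q=\sum(-1)^aq^k[x]\in N[q^{\pm1}],
\]
where the sum runs over its cells $h_x[a]\langle k\rangle$. Its value at $q=1$ is the class of $UC$. By lemma \ref{lifts}(1), its value at $q=(-1)^s$ is the class of any lift of $C$.

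Each $\Lambda(-,-)_w$ restricts to a bimodule over any two of the $\Lambda_j$, and this bimodule is perfect in each variable. Hence
\[
\chi_q([x],[y])=\sum_wq^w\chi(\Lambda(x,y)_w)
\]
is well defined on $N$. We extend it to a sesquilinear form on $N\otimes\Q(q)$, using $q\mapsto q^{-1}$ in the first variable. Its matrix is block triangular, and the diagonal blocks are the Euler forms of the $\per\Lambda_j$. So it is non-degenerate. It satisfies $\chi_q([C]_q,[C']_q)=\sum_wq^w\chi(\Hom^*(C,C')_w)$.

Fix $i$ and put $\Pcal=\langle\Dcal_1,\dots,\Dcal_i\rangle$ and $\Qcal=\langle\Dcal_{i+1},\dots,\Dcal_n\rangle$. Define $\Pcal'$ and $\Qcal'$ in $\per\Gamma$ in the same way. Let $V_\Pcal$ and $V_\Qcal$ be the subspaces of $N\otimes\Q(q)$ spanned by the $[C]_q$ with $UC$ in $\Pcal$ and in $\Qcal$, respectively. Since $\chi_q(V_\Qcal,V_\Pcal)=0$, we have
\[
\dim V_\Pcal+\dim V_\Qcal\leq\dim N.
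\]
The space $N(\Pcal)$ is spanned by classes of components of the $h_x$. By ($*$), these classes are specialisations of elements of $V_\Pcal\cap N[q^{\pm1}]$, and the same holds for $N(\Pcal')$. Specialisation does not increase rank, so $\rho(\Pcal)$ and $\rho(\Pcal')$ are at most $\dim V_\Pcal$. Likewise $\rho(\Qcal)$ and $\rho(\Qcal')$ are at most $\dim V_\Qcal$. But
\[
\rho(\Pcal)+\rho(\Qcal)=\dim N=\rho(\Pcal')+\rho(\Qcal'),
\]
so all these inequalities are equalities. Thus $\rho(\Pcal)=\rho(\Pcal')$ for every $i$, and taking differences gives $\rho(\Dcal_i)=\rho(\Dcal_i')$.
\end{proof}

\section{Doubled glueings}

In this section $\Acal$ and $\Bcal$ are saturated categories, $M$ is a bimodule whose values have finite dimensional cohomology, and $\Dcal$ is the glueing of $\Acal$ and $\Bcal$ along $M\oplus M$.

\begin{theorem}\label{main}
For every semiorthogonal decomposition $\Dcal=\langle\Dcal_1,\dots,\Dcal_n\rangle$ there are semiorthogonal decompositions $\Acal=\langle\Acal_1,\dots,\Acal_n\rangle$ and $\Bcal=\langle\Bcal_1,\dots,\Bcal_n\rangle$ such that, for each $i$,
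\begin{enumerate}
\item[(a)] $\rho(\Dcal_i)=\rho(\Acal_i)+\rho(\Bcal_i)$;
\item[(b)] if $\Dcal_i$ is inert, then $\Dcal_i\simeq\Acal_i\oplus\Bcal_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $\Dcal=\per\Lambda$, where $\Lambda$ is triangular with bimodule $Mu\oplus Mv$ and $u$, $v$ label the two copies of $M$. Give $Mu$ weight one and everything else weight zero, and take $s=1$. Let $m\in M$, and let $f$ and $g$ be morphisms of $\Lambda_1$ and $\Lambda_2$. By (\ref{sign}), the element $mu$ has degree $|m|-1$ in $\Lambda^{(1)}$, and
\[
g*(mu)=(gm)u,\qquad(mu)*f=(-1)^{|f|}(mf)u.
\]
All other compositions are unchanged. Put $\delta(mu)=(-1)^{|m|}mv$, and let $\delta$ vanish in weight zero. Then
\[
\delta(g*mu)=(-1)^{|g|}g*\delta(mu),\qquad\delta(mu*f)=\delta(mu)*f,\qquad d\delta+\delta d=0=\delta^2.
\]
So theorem \ref{reduction} applies. The bimodule of $\Gamma$ is acyclic, because $\delta$ maps $Mu$ bijectively onto $Mv$. Hence $\per\Gamma\simeq\Acal\oplus\Bcal$, and we have shown that $\Dcal\red\Acal\oplus\Bcal$. Finally, every thick subcategory of $\Acal\oplus\Bcal$ is the direct sum of its intersections with $\Acal$ and $\Bcal$.
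\end{proof}

The hypothesis in (b) cannot be dropped. For $\Acal=\Bcal=\per\K$ and $M=\K$ we get $\Dcal\simeq\Dcal^b(\Pbb^1)$, which is not equivalent to $\Acal\oplus\Bcal$.

\begin{corollary}\label{embedding}
A connected inert category is equivalent to an admissible subcategory of $\Dcal$ if and only if it is equivalent to an admissible subcategory of $\Acal$ or of $\Bcal$.
\end{corollary}
\begin{proof}
If $\Pcal\subseteq\Dcal$ is admissible, connected and inert, apply the theorem to $\langle\Pcal,{}^\perp\Pcal\rangle$. The converse is clear.
\end{proof}

\begin{corollary}\label{exceptional}
The maximal length of an exceptional collection in $\Dcal$ is the sum of the maximal lengths in $\Acal$ and in $\Bcal$. Moreover, $\Dcal$ has a full exceptional collection if and only if both $\Acal$ and $\Bcal$ have one.
\end{corollary}
\begin{proof}
An exceptional collection of length $l$ in $\Dcal$ gives a semiorthogonal decomposition with $l$ terms equivalent to $\per\K$, and with one further term if the collection is not full. The category $\per\K$ is connected and inert. So each of these $l$ terms yields an exceptional object of $\Acal$ or of $\Bcal$. We obtain exceptional collections in $\Acal$ and $\Bcal$ of total length $l$, and both are full if the given one is. Conversely, collections in $\Acal$ and $\Bcal$ can be concatenated.
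\end{proof}

Call a semiorthogonal decomposition an \textbf{inert composition series} if its terms are non-zero, inert, and have no non-trivial semiorthogonal decomposition. Such terms are connected, so the same argument gives a Jordan--H\"older statement.

\begin{corollary}
The multisets of terms of the inert composition series of $\Dcal$ are, up to equivalence, exactly the unions of such a multiset for $\Acal$ and one for $\Bcal$. In particular, if this multiset is unique for $\Acal$ and for $\Bcal$, then it is unique for $\Dcal$.
\end{corollary}

For algebras, corollary \ref{embedding} takes the following form.

\begin{corollary}
Let $A$ and $B$ be finite dimensional algebras of finite global dimension, let $L$ be a finite dimensional $B$-$A$-bimodule, and put
\[
S=\begin{pmatrix}A&0\\ L\oplus L&B\end{pmatrix}.
\]
Let $C$ be a connected finite dimensional algebra with $\HH^1(C)=0$. If $\per C$ is one side of a recollement of $\Dcal^b(S)$, then it is one side of a recollement of $\Dcal^b(A)$ or of $\Dcal^b(B)$.
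\end{corollary}
\begin{proof}
The sides of the recollements of a saturated category are its admissible subcategories. If such a subcategory is triangle equivalent to $\per C$, then it has a generator whose dg endomorphism algebra has cohomology $C$, placed in degree zero. So it is Morita equivalent to $\per C$, which is connected and inert. Since $\Dcal^b(S)$ is the glueing of $\Dcal^b(A)$ and $\Dcal^b(B)$ along two copies of the bimodule induced by $L$, corollary \ref{embedding} applies.
\end{proof}

The next two examples show that the second copy of $M$ is essential.

\begin{example}
The algebra considered in \cite{Kuznetsov13} is directed with three vertices. It has an exceptional module whose orthogonal $\Acal$ contains no exceptional object. Its derived category is thus the glueing of $\Acal$ and $\per\K$ along some bimodule $M$, and it has a full exceptional collection of length three. By corollary \ref{exceptional}, the glueing along $M\oplus M$ does not even contain an exceptional pair.
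\end{example}

\begin{example}\label{ex krah}
Let $\K=\mathbb{C}$ and let $X$ be the blow-up of $\Pbb^2$ in ten general points. By \cite{Krah24}, the category $\Dcal^b(X)$ is the glueing, along some bimodule $M$, of a non-zero category $\Acal$ with $K_0(\Acal)=0$ and a category $\Bcal$ generated by an exceptional collection of length thirteen. Let $\Dcal$ be the glueing along $M\oplus M$. Every additive invariant takes the same value on $\Dcal$ and on $\Dcal^b(X)$, and their Euler forms are isomorphic. However, $\Dcal^b(X)$ has a full exceptional collection, while $\Dcal$ has none by corollary \ref{exceptional}.
\end{example}

\section{Products with projective spaces}

For $X\times\Pbb^1$ we could quote theorem \ref{main}. To reach higher dimensions we pass through weighted projective spaces. Given positive integers $a_0,\dots,a_n$, let $S_e$ be the span of the monomials $x_0^{e_0}\cdots x_n^{e_n}$ with $\sum a_ie_i=e$. Let $B(a_0,\dots,a_n)$ be the $\K$-linear category whose objects are the integers $0\leq i<a_0+\dots+a_n$, and in which the morphisms from $i$ to $j$ are $S_{j-i}$. For a saturated category $\Acal$, choose a model $A$ such that $H^0(A)\ra\per A$ is an equivalence, and put
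\[
\Acal(a_0,\dots,a_n)=\per\bigl(A\otimes B(a_0,\dots,a_n)\bigr).
\]
The dg category $A\otimes B(a_0,\dots,a_n)$ is triangular, with one copy of $A$ for each object $i$. If $\Acal=\Dcal^b(X)$ and all the $a_i$ are $1$, we get $\Dcal^b(X\times\Pbb^n)$ by Beilinson's theorem \cite{Beilinson78}. At the other extreme, $\Acal(a)$ is the direct sum of $a$ copies of $\Acal$.

\begin{proposition}\label{merging}
We have $\Acal(a,a,a_2,\dots,a_n)\red\Acal(2a,a_2,\dots,a_n)$.
\end{proposition}
\begin{proof}
Grade $B=B(a,a,a_2,\dots,a_n)$ by the exponent of $x_0$, and give $A$ weight zero. The category $B^{(1)}$ has the same composition as $B$, but $x_0$ has degree $-1$. The sign in (\ref{sign}) is the Koszul sign, so $(A\otimes B)^{(1)}=A\otimes B^{(1)}$. For a monomial $f$ in $x_1,\dots,x_n$ put
\[
\delta(x_0^ef)=\epsilon(e)\,x_0^{e-1}x_1f,\qquad\text{where }\epsilon(e)=\begin{cases}1&\text{if $e$ is odd,}\\ 0&\text{if $e$ is even.}\end{cases}
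\]
This preserves each $S_{j-i}$, since $a_0=a_1$. It has degree $1$ and weight $-1$, and its square is zero. It is a derivation of $B^{(1)}$, because $\epsilon(e+e')=\epsilon(e)+(-1)^e\epsilon(e')$. Theorem \ref{reduction}, applied to $1\otimes\delta$, gives
\[
\Acal(a,a,a_2,\dots,a_n)\red\per\bigl(A\otimes(B^{(1)},\delta)\bigr).
\]

The cycles of $\delta$ are spanned by the monomials in which $x_0$ has an even exponent. The boundaries are spanned by those among them which are divisible by $x_1$. Let $B'$ be the subcategory spanned by the monomials in $y=x_0^2$ and $x_2,\dots,x_n$. Then the inclusion $B'\ra(B^{(1)},\delta)$ is a quasi-equivalence. The category $B'$ differs from $B(2a,a_2,\dots,a_n)$ only in that $y$ has cohomological degree $-2$. Grade it by the exponent of $y$ and apply theorem \ref{reduction} once more, with $s=-2$ and $\delta=0$. This gives $\per(A\otimes B')\red\Acal(2a,a_2,\dots,a_n)$.
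\end{proof}

\begin{corollary}\label{products}
Let $X$ be a smooth projective variety and let $P=\Pbb^{n_1}\times\dots\times\Pbb^{n_t}$, where each $n_i+1$ is a power of $2$. Put $m=\prod_i(n_i+1)$. Then $\Dcal^b(X\times P)\red\Dcal^b(X)^{\oplus m}$.
\end{corollary}
\begin{proof}
Start from $2^r$ entries equal to $1$ and merge equal entries repeatedly. Proposition \ref{merging} gives $\Acal(1,\dots,1)\red\Acal(2^r)=\Acal^{\oplus2^r}$ for every saturated category $\Acal$. Apply this to one factor of $P$ at a time.
\end{proof}

\begin{theorem}\label{cancellation}
Let $X$ and $Y$ be connected smooth projective varieties, and let $P$ be a product of projective spaces with dimensions of the form $2^r-1$. Suppose that $Y$ has no non-trivial $\Gm$-action. Then $\Dcal^b(Y)$ embeds fully faithfully in $\Dcal^b(X\times P)$ if and only if it embeds fully faithfully in $\Dcal^b(X)$.
\end{theorem}
\begin{proof}
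By \cite{Orlov97}, a fully faithful triangle functor $\Dcal^b(Y)\ra\Dcal^b(X\times P)$ is a Fourier--Mukai functor. So its image is an admissible subcategory which is Morita equivalent to $\Dcal^b(Y)$. It is inert by proposition \ref{criteria}. By corollary \ref{products} it is equivalent to an admissible subcategory of $\Dcal^b(X)^{\oplus m}$, and since it is connected it lies in one summand. For the converse, compose with the pullback along $X\times P\ra X$.
\end{proof}

The same proof applies to every connected inert admissible subcategory of $\Dcal^b(X\times P)$. If $\Dcal^b(X)$ has no non-trivial semiorthogonal decomposition, as happens when the canonical bundle of $X$ is trivial, then corollary \ref{products} also constrains the other admissible subcategories: $\rho$ of each of them is a multiple of $\rho(\Dcal^b(X))$.

Finally we turn to projective spaces themselves. Recall that a \textbf{phantom} is a non-zero admissible subcategory whose Grothendieck group vanishes.

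\begin{corollary}\label{phantoms}
Suppose that $n+1=2^p+2^{p'}$ with $p,p'\geq0$; this includes $n=3,4,5$. Then every inert admissible subcategory of $\Dcal^b(\Pbb^n)$ is generated by an exceptional collection. In particular, $\Dcal^b(\Pbb^n)$ contains no phantom $\Pcal$ with $\HH^1(\Pcal)=0$.
\end{corollary}
\begin{proof}
Put $a=2^p$ and $b=2^{p'}$. Proposition \ref{merging} gives $\Dcal^b(\Pbb^n)\red\per B(a,b)$. No morphism of $B(a,b)$ involves the product $x_0x_1$, because its objects differ by less than $a+b$. So $B(a,b)$ is the path category of the acyclic quiver with arrows $i\ra i+a$ and $i\ra i+b$. An inert admissible subcategory of $\Dcal^b(\Pbb^n)$ is therefore equivalent to an admissible subcategory of the derived category of a finite dimensional hereditary algebra. Such a subcategory is generated by an exceptional collection \cite[section 6]{Krause12}. The last claim follows from proposition \ref{criteria}(1).
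\end{proof}

\begin{remark}
The restriction on dimensions in corollary \ref{products} is a limit of the method. The passage from $\Lambda$ to $\Gamma$ preserves the Euler form modulo $2$. The Gram matrix of $\Ocal,\dots,\Ocal(n)$ on $\Pbb^n$ is the identity modulo $2$ if and only if $(1-t)^{n+1}\equiv1$ modulo $(2,t^{n+1})$, that is, if and only if $n+1$ is a power of $2$. We do not know whether theorem \ref{cancellation} holds for $P=\Pbb^2$.
\end{remark}

\end{document}
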